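\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathfrak D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\scp}[1]{\langle #1\rangle}

\title{From instantons on ALH spaces to singular monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
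We construct a Nahm transform on every ALH gravitational instanton and prove
that it is invertible. Apart from one specified family of summands on each
side, it matches finite energy unitary instantons, of any rank and any holonomy
at infinity, with twisted monopoles with Dirac singularities on the quotient of
a flat three-torus by $\pm1$.
\end{abstract}

\section{Introduction}

On a gravitational instanton $X$, one expects a \emph{Nahm transform} to match
\begin{enumerate}
\item anti-self-dual (ASD) connections of finite energy on $X$, and
\item singular solutions of a dimensional reduction of the ASD equation, on a
flat space determined by the geometry of $X$ at infinity.
\end{enumerate}

For flat $X$, this expectation goes back to the ADHM construction \cite{ADHM}
and to Nahm \cite{Nahm}. It was confirmed in many cases, beginning with the
work of Corrigan--Goddard \cite{CG}, Hitchin \cite{Hi} and Braam--van Baal
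\cite{BvB}; see the survey \cite{Ja}. Among curved spaces, the ALE case is the
theorem of Kronheimer--Nakajima \cite{KN}. On multi-Taub--NUT spaces the dual
objects are the bows of Cherkis \cite{Che}, and Cherkis, Larra\'in-Hubach and
Stern \cite{CLS} proved the correspondence for generic holonomy at infinity.
Transforms built from a universal family of instantons on a hyperk\"ahler
manifold, notably on a K3 surface, are studied in \cite{BBH,BJ,Li}.

The gravitational instantons with a cylindrical end are called ALH. Their flat
model $\R\times T^3$ is well understood. Charbonneau \cite{Ch} transformed
$\mathrm{SU}(2)$-instantons on it into singular monopoles on the dual torus,
Yoshino \cite{Yo} treated arbitrary rank, and Charbonneau--Hurtubise \cite{CH}
proved an inversion theorem. To our knowledge, no transform has been
constructed on a non-flat ALH space. Such a space is simply connected, so it
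has no flat line bundles to twist with.

We solve this problem here, with no genericity assumption on the metric or on
the instanton. The method is that of \cite{Ch}, with the flat line bundles
replaced by a family of rigid rank two instantons. The symmetry $z\mapsto-z$ of
the resulting monopoles has an algebraic precedent in the symmetric elliptic
difference equations of Rains \cite{Ra}. Our inversion follows the Green's
function method of \cite{CG,BvB}.

Section \ref{sec:flat} recalls the flat case and fixes notation, and Section
\ref{sec:heur} carries out the formal computations. Section \ref{sec:fred}
supplies the Fredholm theory that justifies them. We can then state the main
result, Theorem \ref{thm:main}, and compute the rank of the transform. The rest
of the proof has three parts: the rigid instantons are built in Section
\ref{sec:rigid}, the Higgs fields are estimated in Section \ref{sec:higgs}, and
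the two transforms are shown to be inverse in Section \ref{sec:inv}.

\section{The flat cylinder and the ALH spaces}\label{sec:flat}

Let $T=\R^3/\Lambda$ have orthonormal coordinates $y_j$. For $w$ in the dual
torus $\hat T=\R^3/2\pi\Lambda^*$, let $L_w$ be the flat line bundle with
connection $d+iw\cdot dy$. In \cite{Ch}, an instanton on $\R\times T$ is twisted
by $L_z$, and its $L^2$ harmonic spinors form a bundle over $z\in\hat T$. Three
features of that construction survive in ours. Weighted spaces and wall
crossing control the Dirac operator. The Higgs field comes from multiplication
by the cylinder coordinate $t$. Finally, when $z$ is at distance $\lambda$ from
a point where the operator is not Fredholm, harmonic spinors spread over a
length $1/\lambda$, and this gives the Higgs field a simple pole.

An \emph{ALH space} is a complete, connected, non-flat hyperk\"ahler
$4$-manifold $X$ which, outside a compact set, converges exponentially with all
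derivatives to $(0,\infty)\times T$. By Chen--Chen \cite[Thms 1.2, 1.3]{CC},
$X$ is the complement of a smooth fibre in a rational elliptic surface. Hence
$X$ is simply connected, and the image of $H^2_c(X;\Z)$ in $H^2(X;\Z)$ is the
lattice $E_8$ for the negative $\scp{\,,}$ of the intersection form.

Extend $t$ to a smooth function $t\geq1$ on $X$ and put $X_R=\{t\leq R\}$. Let
$\chi$ be a cut-off function supported on the end and equal to $1$ far out. As
$X$ is parabolic, bounded subharmonic functions obey the maximum principle on
its end. In particular, a bounded harmonic section of a unitary bundle on $X$
is parallel. All Laplacians are nonnegative.

Let $e_0=1,e_1,e_2,e_3$ be the unit quaternions, seen as $2\times2$ matrices.
Let $I_0=1$, and let the complex structures $I_1$, $I_2$, $I_3=I_1I_2$ act on
covectors, with $I_jdt\to dy_j$ at infinity. We use local orthonormal coframes
$v^k=I_kv^0$. The ASD equation is then $F_{01}+F_{23}=0$ together with its
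cyclic permutations in $1,2,3$. The bundle $S^+$ is the trivial bundle $\C^2$,
and the positive Dirac operator is $\DD=\sum\bar e_k\nabla_k$. For an ASD
connection,
\[\DD^*\DD=\Delta:=\nabla^*\nabla .\]
An \emph{instanton} is a Hermitian bundle $V$ on $X$ with a unitary ASD
connection whose curvature is in $L^2$. Its energy is
$k(V)=-\int \mathrm{ch}_2(V)$.

\section{The Nahm transform heuristic}\label{sec:heur}

Let $U\subset\R^3$ be open. Given a unitary connection and a skew-Hermitian
Higgs field $\Phi$ over $U$, write $\nabla'_j$ for the covariant derivatives,
and set $\nabla'_0=\Phi$ and $F'_{mn}=[\nabla'_m,\nabla'_n]$. The ASD equation
for $F'$ is the Bogomolny equation, and its solutions are called
\emph{monopoles}. For a monopole, $\DD'=\sum\bar e_n\nabla_n'$ satisfies
$\DD'^*\DD'=\Delta':=-\sum\nabla_n'^{\,2}$.

Consider a rank two bundle $E$ on $X\times U$ with a unitary connection and a
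Higgs field. Let $A$ be the part of the connection along $X$, and put
\[a_n=[\nabla'_n,d_A],\qquad\text{so that }a_0=-d_A\Phi .\]
We call $E$ a \emph{kernel} if the restrictions $E_z$ to $X\times\{z\}$ are
instantons, the restrictions $E(x)$ to $\{x\}\times U$ are monopoles, and the
$a_n$ are trace-free with
\begin{equation}\label{eq:kernel}
a_n=I_na_0,\qquad d_A^*a_n=0 .
\end{equation}
We give $\g=\mathfrak{su}(E)$ the operator norm, so that $\xi^*\xi=|\xi|^2$.
The Bianchi identity
\begin{equation}\label{eq:bianchi}
\nabla'_ma_n-\nabla'_na_m=-d_AF'_{mn}
\end{equation}
gives the first of the equations
\begin{equation}\label{eq:coulomb}
\nabla'_0a_1-\nabla'_1a_0+\nabla'_2a_3-\nabla'_3a_2=0,\qquad
\textstyle\sum_n\nabla'_na_n=0,
\end{equation}
and applying $I_1$ gives the second. With $b=\sum_k\bar e_k\,(a_0)_k$, the
relation $a_n=I_na_0$ can be written in either of the forms
\begin{equation}\label{eq:comm}
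[\nabla'_n,\DD]=b\,\bar e_n,\qquad [\nabla_k,\DD']=b^*\bar e_k .
\end{equation}

\subsection{First viewpoint: harmonic spinors on $X$}

Let $V$ be an instanton, and suppose that $\DD$ is injective and Fredholm on
$\Hom(V,E_z)$. Put $G=\Delta^{-1}$, so that $P=1-\DD G\DD^*$ is the projection
onto
\[\hat V_z:=\ker\DD^*\cap L^2 .\]
The operators $P\nabla'_n$ give $\hat V$ a connection and a Higgs field. Regard
the inclusion of $\hat V_z$ in $L^2$ as a section $\psi$ of
$S^-\otimes V^*\otimes E\otimes\hat V^*$ over $X\times U$, and set
\[\varphi=2Gb^*\psi .\]
In this section we compute formally. Below, $\tr$ is the trace over $\C^2$.

\begin{lemma}\label{lem:formal}
The bundle $\hat V$ is a monopole, with curvature
\begin{equation}\label{eq:curv}
\psi^*F'_{mn}\psi+\psi^*bG(\bar e_me_n-\bar e_ne_m)b^*\psi .
\end{equation}
The pair $(\psi,\varphi)$ solves the system
\begin{equation}\label{eq:system}
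\begin{aligned}
\DD^*\psi&=0,&\quad \nabla'_n\psi&=-\tfrac12\DD e_n\varphi,&\quad
\Delta\varphi&=2b^*\psi,\\
\DD'^*\varphi&=0,& \nabla_k\varphi&=-\tfrac12\DD' e_k\psi,&
\Delta'\psi&=2b\varphi .
\end{aligned}
\end{equation}
Moreover
\begin{equation}\label{eq:green}
\Delta'G:=-\textstyle\sum_n[\nabla'_n,[\nabla'_n,G]]=\tr\varphi\varphi^* .
\end{equation}
\end{lemma}

\begin{proof}
By definition of the structure on $\hat V$, the derivative $\nabla'_n\psi$ is
orthogonal to $\ker\DD^*$. Differentiating $\DD^*\psi=0$ then gives
$\nabla'_n\psi=-\DD Ge_nb^*\psi$. This proves the first line of
\eqref{eq:system}, and the Gauss equation gives \eqref{eq:curv}. Both terms of
\eqref{eq:curv} are ASD.

Differentiating again,
\[-2\nabla'_m\nabla'_n\psi=b\,\bar e_me_n\varphi+\DD e_n\nabla'_m\varphi .\]
The self-dual part of the left side vanishes, and so does that of
$\bar e_me_n$. The component $01+23$ therefore reads
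$\DD e_1\sum e_n\nabla'_n\varphi=0$. Since $\DD$ is injective,
$\DD'^*\varphi=0$. Summing over $m=n$ now gives $\Delta'\psi=2b\varphi$. The
formula for $\nabla_k\varphi$ follows from the one for $\nabla_n'\psi$, because
$\sum_n\bar e_nqe_n=4\operatorname{Re}q$ for every quaternion $q$.

By \eqref{eq:kernel} and \eqref{eq:coulomb},
\[[\nabla'_n,\Delta]=\tr(e_nb^*\DD)=\tr(\DD^*b\bar e_n),\qquad
\textstyle\sum_n[\nabla'_n,[\nabla'_n,\Delta]]=4\tr b^*b .\]
For $2\times2$ matrices $Q_1,Q_2$ with operator entries,
$\sum_n\tr(e_nQ_1)\tr(Q_2\bar e_n)=2\tr Q_1Q_2$. Thus
\[\textstyle\sum_n[\nabla'_n,[\nabla'_n,G]]
=4G\tr(b^*\DD G\DD^*b)G-4G\tr(b^*b)G=-4G\tr(b^*Pb)G,\]
and $P=\psi\psi^*$ gives \eqref{eq:green}.
\end{proof}

\subsection{Second viewpoint: harmonic spinors on the dual torus}

The identities just used are unchanged if primed and unprimed operators are
exchanged and $b$ is replaced by $b^*$. So let $M$ be a monopole, and suppose
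that $\DD'$ is injective and Fredholm on $\Hom(M,E(x))$. With
$G'=\Delta'^{-1}$, the spaces
\[\check M_x:=\ker\DD'^*\cap L^2\]
form a bundle on $X$. Its connection is ASD, by the analogue of
\eqref{eq:curv}. Let $\varphi$ now be the inclusion, and put
$\psi=2G'b\varphi$. The same system \eqref{eq:system} holds, and
\begin{equation}\label{eq:green2}
\Delta G'=\tr\psi\psi^* .
\end{equation}
The system suggests that $\varphi$ identifies $V$ with the transform of
$\hat V$. We will prove this by integrating \eqref{eq:green} and
\eqref{eq:green2} on the diagonal.

\section{Fredholmness of the Dirac operator}\label{sec:fred}

We first need the rate at which an instanton approaches its limit. For the
product metric, see \cite{Yo}. The proof below uses the \L ojasiewicz method of
Morgan--Mrowka--Ruberman \cite{MMR}.

\begin{lemma}\label{lem:decay}
Let $V$ be an instanton, and let $e(s)$ be its energy in $\{t\geq s\}$. Then
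$e(s)=O(s^{-3})$. In some gauge on the end, the connection is $\Gamma+O(1/t)$,
where $\Gamma=\bigoplus L_{w_j}$ is flat. If the $w_j$ are distinct, the
convergence is exponential with all derivatives.

The two $O$-bounds are uniform in any family of fixed rank on which $e(s)\to0$
uniformly. Two instantons with the same rank and $c_1$ have energies differing
by an integer.
\end{lemma}

\begin{proof}
Let $\vartheta(B)\in\R/\Z$ be the Chern--Simons invariant of a unitary
connection $B$ on $T$. It vanishes on flat connections, whose moduli space is
connected. We claim that, when $F_B$ is small in $C^1$,
\begin{equation}\label{eq:loj}
\dist(\vartheta(B),\Z)\leq C\|F_B\|_{L^2}^{3/2}.
\end{equation}
By Uhlenbeck compactness we may write $B=\Gamma+\alpha$ in Coulomb gauge, with
$\alpha$ small in $W^{1,2}$ and $\Gamma$ one of finitely many flat connections.
Let $\alpha_0=\sum Q_jdy_j$ be the harmonic part of $\alpha$, and put
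$\alpha_1=\alpha-\alpha_0$. The $Q_j$ are parallel, so $\alpha_0\wedge\alpha_0$
is harmonic. It is therefore orthogonal to $*\alpha_1$ and to
$d_\Gamma\alpha_1$. Hence
\[\vartheta(B)=c\tr Q_1[Q_2,Q_3]+O(\|\alpha_1\|^2_{W^{1,2}}),\qquad
\|\alpha_0\wedge\alpha_0\|+\|\alpha_1\|_{W^{1,2}}\leq C\|F_B\| .\]
It remains to prove, for skew-Hermitian matrices, that
\[|\tr Q_1[Q_2,Q_3]|\leq C\bigl(\textstyle\sum|[Q_i,Q_j]|\bigr)^{3/2}.\]
We use induction on their size. By homogeneity, take the triple trace-free and
of norm one. By compactness, it suffices to work near a commuting triple
$\Gamma$. The splitting above applies again, with conjugation for gauge
transformations and $[\Gamma\wedge\cdot\,]$ for $d_\Gamma$. It reduces the
inequality to the centralizer of $\Gamma$, which is a sum of smaller blocks.
This proves \eqref{eq:loj}. Near a flat connection with distinct $w_j$, the
$Q_j$ commute, and the exponent $3/2$ improves to $2$.

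Far out on the end, $\epsilon$-regularity bounds the curvature and its
derivatives by the $L^2$ norm of the curvature on a unit ball. By Stokes'
theorem, $\pm e(s)$ is congruent to the Chern--Simons invariant of the slice
$\{t=s\}$. So \eqref{eq:loj} gives $e\leq C(-e')^{3/4}$, and $e=O(s^{-3})$. By
Cauchy--Schwarz,
\[\int_R^{2R}\sup_{t=s}|F|\,ds\leq C\bigl(R\,e(R-1)\bigr)^{1/2}\leq C/R ,\]
and likewise for the derivatives of $F$. Integrating in temporal gauge gives
the limit $\Gamma$ and the rate $1/t$. For distinct $w_j$ we get $e\leq-Ce'$,
hence exponential decay. Finally, bundles on $X$ are classified by rank and
$c_1$, so the last assertion follows from Stokes' theorem.
\end{proof}

\begin{lemma}\label{lem:fred}
Let $W$ be an instanton with limit $\Gamma=\bigoplus L_{w_j}$, and let
$\lambda=\min_j\dist(w_j,0)$.
\begin{enumerate}
\item For $R$ large and $u$ compactly supported in $\{t\geq R\}$,
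\begin{equation}\label{eq:basic}
\|\nabla_\Gamma u\|\leq2\|\DD^*u\|+C\|u\|/R .
\end{equation}
\item If $\lambda>0$, then $\DD\colon W^{1,2}\to L^2$ is injective and
Fredholm, and $\dim\ker\DD^*=k(W)-\rk W$. Solutions of $\DD^*\psi=0$ of
polynomial growth decay exponentially, and satisfy
\begin{equation}\label{eq:spread}
\|t\psi\|\leq C\|\psi\|/\lambda .
\end{equation}
\item Suppose that $W$ converges exponentially. Let $h$ be the number of $w_j$
equal to $0$, and $h^0$ the dimension of the space of parallel sections of $W$.
On spaces with a small decaying exponential weight, $\DD^*$ has cokernel of
dimension $2h^0$ and kernel of dimension
\begin{equation}\label{eq:index}
k(W)-\rk W-h+2h^0 .
\end{equation}
\end{enumerate}
The constants depend only on $X$ and on the bound $O(1/t)$ for the connection.
\end{lemma}

\begin{proof}
On the flat cylinder, $\|\DD_\Gamma^*u\|=\|\nabla_\Gamma u\|\geq\lambda\|u\|$.
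Our operator differs from $\DD_\Gamma^*$ by $O(1/t)$ in order zero and by an
exponentially small term in order one. This gives \eqref{eq:basic}, and the
same estimate holds for $\DD$. If $\lambda>0$, both operators are thus bounded
below outside a compact set, and so are Fredholm. An element of $\ker\DD$ is
parallel and in $L^2$, hence zero.

Take $R=C_0/\lambda$ with $C_0$ large. If $\DD^*\psi=0$ and $\zeta$ is a
Lipschitz function supported in $\{t\geq R\}$, then
$\lambda\|\zeta\psi\|\leq C\||d\zeta|\psi\|$. Truncated exponential weights give
the decay. The choice $\zeta=\min((t-R)_+,N)$, with $N\to\infty$, gives
\eqref{eq:spread}.

In (3), the spectrum of the cross-sectional operator is symmetric. So the
theorem of Atiyah--Patodi--Singer \cite{APS} gives the index
$k(W)-c\rk W-h$, where $c=\int\hat A(X)$. The cokernel consists of solutions of
$\DD u=0$ of slow exponential growth. By the asymptotic expansion of harmonic
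spinors (\cite[\S4]{Ch}, \cite{LM}) they are bounded, hence parallel. For
$W=\C$ the kernel vanishes by Bochner's formula, so $c=1$. This proves (3).

The index in (2) is given by the same formula. Indeed, cutting the connection
off to $\Gamma$ is a compact perturbation, and changes $\int\mathrm{ch}_2$ by
an amount tending to zero.
\end{proof}

When $\lambda>0$, the operators $G$ and $P$ also preserve spaces with small
exponential weights. This justifies Lemma \ref{lem:formal} for a kernel whose
Higgs field grows linearly.

We turn to the dual side. Let $W'$ be a monopole on the complement of a finite
set in $\hat T$. Its singularities are of \emph{Dirac type} if its Higgs field
is $O(1/\dist)$ near each of them. Mochizuki--Yoshino \cite[Thm 1.1]{MY} prove
that this is equivalent to Kronheimer's condition: the lift of $W'$ by the Hopf
map extends to a smooth ASD connection across the origin of $\R^4$.

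Let $H$ be the completion of the compactly supported sections for the norm
$(\|u\|^2+Q(u))^{1/2}$, where $Q(u)=\sum_{n=0}^3\|\nabla'_nu\|^2$. By Kato's
inequality, $H$ embeds in $L^6$, and hence compactly in $L^2$. Cutting off near
the punctures shows that a bounded section with $Q(u)<\infty$ lies in $H$.

\begin{lemma}\label{lem:fred2}
The operator $\DD'\colon H\to L^2$ is Fredholm. Its kernel consists of the
spinors killed by all four $\nabla'_n$.
\end{lemma}

\begin{proof}
We have $\|\DD'u\|^2=Q(u)$. This gives the kernel and, by compactness of the
embedding, the closed range. Near a puncture, write the flat metric of $\R^4$
in Gibbons--Hawking form, with potential $\mathsf v=1/(2\dist)$. On invariant
sections, the Dirac operator of the lift is $\mathsf v^{-1/2}\DD'$, and the
volume form is $\mathsf v\,dz\,d\theta$. So an $L^2$ solution of
$\DD'^*\varphi=0$ lifts to an $L^2$ harmonic spinor $\mathsf v^{-1/2}\varphi$,
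with the same norm up to a constant. Such a spinor extends smoothly over the
origin. Elliptic estimates then show that the unit ball of the cokernel is
compact.
\end{proof}

\section{Nahm transform: instantons to singular monopoles}\label{sec:result}

Each $\alpha\in E_8$ has a unique $L^2$ harmonic representative \cite{APS}. It
is ASD and decays exponentially. So $\alpha$ determines a rank one instanton
$N_\alpha$, with $k(N_\alpha)=|\alpha|^2/2$, and every rank one instanton is of
this form. Taking limits gives a homomorphism $\hol\colon E_8\to\hat T$.

\begin{lemma}\label{lem:frame}
There is $\beta\in E_8$ with $|\beta|^2=4$ such that $\hol\gamma\neq0$ whenever
$|\gamma|^2=4$ and $\gamma\equiv\beta$ modulo $2E_8$.
\end{lemma}

\begin{proof}
If $|\alpha|^2=2$ and $\hol\alpha=0$, then \eqref{eq:index} gives the dimension
$-1$ for $W=N_\alpha$, which is absurd. So $\ker\hol$ has minimal norm at least
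$4$. The kissing number in dimension eight is $240$, so $\ker\hol$ contains at
most $120$ pairs $\pm\gamma$ of norm $4$. But the $2160$ vectors of norm $4$ in
$E_8$ form $135$ classes modulo $2E_8$, of sixteen vectors each. See \cite{CS}
for both facts. One of these classes misses $\ker\hol$.
\end{proof}

Fix such a $\beta$, and fix $w_0$ with $2w_0=\hol\beta$. Let $\cN$ be the set of
rank two instantons with determinant $N_\beta$ and $k=2$, modulo gauge
transformations of determinant one. The limit of a member of $\cN$ has the form
$L_{w_0+z}\oplus L_{w_0-z}$, with $z$ defined up to sign. Let $\sigma$ act on
these two summands by $i$ and $-i$.

The reducible members of $\cN$ are the sums
$N_{(\beta+\gamma)/2}\oplus N_{(\beta-\gamma)/2}$, with $\gamma$ as in Lemma
\ref{lem:frame}. Let $\cR\subset\hat T$ be the finite set of their parameters
$\pm z$, and let $\cC$ be the set of eight points with $2z=0$. These sets are
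disjoint, since $2z=\hol\gamma$ on $\cR$. Put
\[U=\hat T\setminus(\cR\cup\cC),\qquad Y=U/\pm1,\qquad r=\dist(z,\cR).\]
The next proposition is proved in Sections \ref{sec:rigid} and \ref{sec:higgs}.

\begin{proposition}\label{prop:kernel}\leavevmode
\begin{enumerate}
\item $\cN$ is compact for $C^\infty_{loc}$ convergence, and $e(s)\to0$
uniformly on it. For each $z\in U$, exactly one member $E_z$ has parameter
$\pm z$.
\item Locally on $U$, the $E_z$ form a kernel, which is canonical up to gauge.
Its Higgs field is odd under $z\mapsto-z$. Locally in $z$, and in a gauge on
the end, $\Phi+t\sigma$ and the connection in the $z$ directions are bounded
with all their $z$-derivatives, and $b\to\sigma$ as $t\to\infty$.
\item On $X\times U$ we have $|\Phi|\leq t+C/r$. The $a_n$ and their
derivatives along $X$ are $O\bigl((1+1/(rt))^{1/2}\bigr)$.
\item For each $x$, the mean over $Y$ of $|a_0|^2$ is $1$, and the mean of
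$|\Phi|^2$ is $t^2+O(t)$.
\end{enumerate}
\end{proposition}

Each $E_z$ has the automorphism $-1$, so the local kernels may fail to glue.
Cover $Y$ by small balls, each carrying a kernel. These kernels are related by
gauge transformations of determinant one, whose triple products are signs. A
\emph{twisted bundle} is given by unitary transition functions whose triple
products are the same signs. For example, $E(x)$ is a twisted bundle. The
homomorphisms between two twisted bundles form an ordinary bundle.

A \emph{twisted monopole} is a monopole $M$ on a twisted bundle over the
complement of a finite set in $Y$. Its Higgs field is odd, meaning that it is
twisted by the orientation line of $Y$. We require Dirac type singularities at
all the punctures, including $\cR\cup\cC$. We identify twisted monopoles that
agree outside a finite set. A homomorphism is called parallel if it is killed
by all four $\nabla'_n$.

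Instantons and twisted monopoles are orthogonal sums of irreducible ones. Call
an irreducible instanton \emph{null} if it is a summand of a member of $\cN$.
Call an irreducible twisted monopole null if it is a summand of some $E(x)$.

We can now define both transforms. If $V$ has limit $\bigoplus L_{w_j}$, put
\[\Sigma_V=\cR\cup\cC\cup\{\pm(w_j-w_0)\}.\]
For $z\notin\Sigma_V$, Lemma \ref{lem:fred} applies to $\Hom(V,E_z)$ with
$\lambda\geq\dist(z,\Sigma_V)$. So $\hat V$ is a solution of the Bogomolny
equation on a twisted bundle over $(\hat T\setminus\Sigma_V)/\pm1$.

For a twisted monopole $M$, lift $\Hom(M,E(x))$ to $\hat T$, and let $\DD'$ act
from even to odd spinors. Norms are taken over $Y$. This operator is Fredholm
by Lemma \ref{lem:fred2}. Near a point of $X$, identify the bundles $E(x)$ by
radial parallel transport. By Proposition \ref{prop:kernel}(3), $\DD'$ then
varies smoothly by terms in $r^{-1/2}L^\infty$, which are bounded from $H$ to
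$L^2$. So $H$ is locally independent of $x$, and the computations of Section
\ref{sec:heur} are valid outside the closed set
\[Z_M=\{x\in X\mid \Hom(M,E(x))\text{ has a nonzero parallel section}\}.\]
Thus $\check M$ is a bundle with an ASD connection on $X\setminus Z_M$. The set
$Z_M$ is empty exactly when $M$ has no null summand.

\begin{theorem}\label{thm:main}
Let $X$ be any ALH space. The transforms $V\mapsto\hat V$ and
$M\mapsto\check M$ are mutually inverse bijections between the isomorphism
classes of
\begin{enumerate}
\item finite energy unitary instantons on $X$ with no null summand, and
\item twisted monopoles on $\hat T/\pm1$, with Dirac type singularities and no
null summand.
\end{enumerate}
They preserve direct sums and irreducibility. The singularities of $\hat V$ lie
in $\Sigma_V$, and
\begin{equation}\label{eq:rank}
\rk\hat V=2k(V)-\scp{c_1(V),\beta}.
\end{equation}
\end{theorem}

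A null instanton either is a line bundle or has rank two and $c_1=\beta$. So
the theorem covers every irreducible $\mathrm{SU}(n)$-instanton with $n\geq2$,
and one of energy $k$ gives a monopole of rank $2k$. Since $-\beta$ also
satisfies Lemma \ref{lem:frame}, every irreducible instanton of rank at least
two is covered by one of these two choices. We do not compute the individual
weights of the singularities, nor do we compare metrics on moduli spaces.

\begin{proof}
By Lemma \ref{lem:higgs} below, $\hat V$ has Dirac type singularities. By Lemma
\ref{lem:energy}, $\check M$ has finite energy when $M$ has no null summand.
Propositions \ref{prop:inv1} and \ref{prop:inv2} show that each transform
preserves the absence of null summands and that the two are inverse. They are
additive by construction, so they preserve irreducibility.

For the rank, the Chern character gives
\[k(\Hom(V,E_z))=2k(V)+2\rk V-\scp{c_1(V),\beta},\]
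and Lemma \ref{lem:fred}(2) gives \eqref{eq:rank}. This holds for every
instanton $V$. In particular, the members of $\cN$, and hence all null
instantons, transform to zero.
\end{proof}

\section{A family of rigid instantons}\label{sec:rigid}

We now prove parts (1) and (2) of Proposition \ref{prop:kernel}. The uniqueness
argument is Mukai's argument for rigid bundles \cite{Mu}. Existence starts from
the Kuranishi model at a reducible connection, as in \cite[Chap.~4]{DK}. In
this section, ``decaying'' refers to Sobolev spaces with a small exponential
weight.

\medskip\noindent\emph{Compactness.}
Consider any rank two instanton with determinant $N_\beta$. The trace of its
curvature contributes $|\beta|^2/4=1$ to its energy. The trace-free part is
nonzero, because $X$ is simply connected and $\beta$ is not divisible by $2$.
By Lemma \ref{lem:decay} and comparison with $N_\beta\oplus\C$, the energy is an
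integer. It is therefore at least $2$.

An Uhlenbeck limit of members of $\cN$ is such an instanton. So no energy is
lost, either to bubbles or along the end. This gives compactness and the
uniform decay of $e$. By Lemma \ref{lem:decay}, the parameter $\pm z$ is a
continuous function on $\cN$.

\medskip\noindent\emph{Uniqueness and rigidity.}
Let $E$ and $E'$ be members of $\cN$ with the same parameter $z\in U$. They are
irreducible and converge exponentially. For $W=\Hom(E',E)$ we have
$k=\rk W=4$ and $h=2$. So \eqref{eq:index} forces $h^0\geq1$, and $E\cong E'$.

For $W=\g\otimes\C$ we have $k=4$, $\rk W=3$, $h=1$ and $h^0=0$. The operator
$d_A^*\oplus d_A^+$ complexifies to two copies of $\DD^*$. By Lemma
\ref{lem:fred}(3), it is therefore an isomorphism on decaying $\g$-valued
forms. By the implicit function theorem, the connection $A$ of $E$ lies in a
smooth family
\[A+\chi\sigma\,\zeta\cdot dy+(\text{decaying terms}),\qquad
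\zeta\in\R^3\text{ small},\]
of instantons with parameter $z+\zeta$. Their energy is an integer depending
continuously on $\zeta$, so they belong to $\cN$.

\medskip\noindent\emph{Existence.}
Let $A_p$ be a reducible member of $\cN$, with parameter $p\in\cR$. Then
$\sigma$ extends to a parallel section, and $\g=\R\sigma\oplus N_\gamma$. We
solve
\[F^+(A_p+\alpha)=0,\qquad d^*_{A_p}\alpha=0,\qquad
\alpha=\chi\sigma(\zeta_0dt+\zeta\cdot dy)+(\text{decaying terms}).\]
By \eqref{eq:index}, the linearization on $N_\gamma$ is onto, and its kernel
$K$ is a quaternionic line. On decaying forms with values in $\R\sigma$ it is
injective, with cokernel spanned by $1$ and the three K\"ahler forms. By
Stokes' theorem, this cokernel pairs nondegenerately with $(\zeta_0,\zeta)$. So
the whole linearization is onto, with kernel $K$.

The small solutions thus form a family $A(\xi)$ in $\cN$, for $\xi\in K$ small.
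It is equivariant for the circle $\exp(\R\sigma)$, and
$A(\xi)=A_p+\xi+O(|\xi|^2)$ on compact sets. Pairing the equations with the
cokernel gives $\zeta_0=0$ and
\[\zeta_j=c\,\scp{I_j\xi,[\sigma,\xi]}_{L^2}+O(|\xi|^3),\qquad c\neq0 .\]
The operator $\frac12[\sigma,\cdot]$ is an orthogonal complex structure on $K$
commuting with the $I_j$. So the quadratic term is a multiple of the Hopf map,
and it induces a homeomorphism $K/\mathrm U(1)\to\R^3$. By degree theory, the
parameters $z=p+\zeta$ fill a neighbourhood of $p$, and $|\xi|^2$ is comparable
to $r$.

The set of $z\in U$ attained by $\cN$ is therefore nonempty. It is open by
rigidity and closed by compactness, so it is all of $U$. This proves (1).

\medskip\noindent\emph{The Higgs field.}
Fix a local family $A=A_z$ as above. The limiting equation $\Delta s=0$ for
sections of $\g$ has two solutions of polynomial growth, $\sigma$ and
$t\sigma$. By self-adjointness and wall crossing, $\Delta$ has index $-1$ on
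decaying sections. It therefore has index $0$ once $\R\chi\sigma$ is added to
its domain. It is then injective, since $A$ is irreducible. So there are unique
sections $\Phi$ and $B_j$, smooth in $z$, such that $\Phi+\chi t\sigma$ and
$B_j$ lie in this enlarged domain and
\[\Delta\Phi=0,\qquad \Delta B_j=d_A^*\,\partial_{z_j}A .\]
Set $\nabla'_0=\Phi$ and $\nabla'_j=\partial_{z_j}+B_j$. The forms
$a_0=-d_A\Phi$ and $a_j=\partial_{z_j}A-d_AB_j$ lie in the kernel of
$d_A^*\oplus d_A^+$, and the $I_j$ preserve this kernel. These forms converge
exponentially to $\sigma\,dt$ and $\sigma\,dy_j$. So $a_j-I_ja_0$ decays, and
it vanishes by rigidity. This is \eqref{eq:kernel}.

Differentiate $d_A^*a_n=0$ with $\nabla'_m$ and use \eqref{eq:bianchi}. We get
\[\Delta F'_{mn}=-2\textstyle\sum_k[(a_m)_k,(a_n)_k].\]
The right side is ASD in $(m,n)$, because $a_n=I_na_0$. So the self-dual part
of $F'$ is bounded and harmonic on $X$. It is then parallel, hence zero. Thus
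$E$ is a kernel.

The section $\Phi$ is characterized as the harmonic section with
$\Phi+t\sigma$ bounded. The $B_j$ are then characterized by $a_j=I_ja_0$. So
the construction commutes with changes of gauge. Replacing $z$ by $-z$ keeps
the instanton and changes the sign of $\sigma$, hence of $\Phi$. This proves
(2).

\section{Asymptotics of the Higgs fields}\label{sec:higgs}

The pole of $\Phi$ at $\cR$ is governed by a small eigenvalue.

\begin{lemma}\label{lem:poincare}
For $R$ large there is $c>0$ such that, for all $z\in U$ and all sections $s$
of $\g$,
\[\|d_{A_z}s\|^2_{L^2(X_R)}\geq c\,r\,\|s\|^2_{L^2(X_R)} .\]
\end{lemma}

\begin{proof}
The members of $\cN$ with parameter outside a neighbourhood of $\cR$ form a
compact set of irreducible connections. For $R$ large, none of them has a
parallel section of $\g$ on $X_R$. This gives the estimate away from $\cR$.

Near $p\in\cR$ we have $A_z=A(\xi)$. We claim that no nonzero element of $K$ is
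exact on $X_R$ when $R$ is large. Otherwise, as $K$ is finite dimensional, some
$\xi\neq0$ is exact on every $X_R$. Its primitives are unique, so
$\xi=d_{A_p}u$ on $X$. Since $\hol\gamma\neq0$, the norm of $u$ on a distant
slice is controlled by that of $\xi$. So $u$ decays, and
$\|\xi\|^2=\scp{d_{A_p}^*\xi,u}=0$, a contradiction.

If the estimate failed, there would be $\xi_i\to0$ and unit sections $s_i$ with
$\|d_{A(\xi_i)}s_i\|=o(|\xi_i|)$. Then $s_i=c_i\sigma+|\xi_i|u_i$, with $u_i$
bounded in $W^{1,2}$. After passing to a subsequence, $c_i\to c_\infty\neq0$
and $\xi_i/|\xi_i|\to\xi$. In the limit,
$d_{A_p}u+c_\infty[\xi,\sigma]=0$ on $X_R$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}(3)]
For small $\delta>0$, the function $t-e^{-\delta t}$ is superharmonic outside
some $X_{R_0}$. Let $\mu=\mu(z)$ be the maximum of $|\Phi|$ on $X_{R_0}$. The
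function $|\Phi|$ is subharmonic and $|\Phi|-t$ is bounded. So the maximum
principle gives $|\Phi|\leq t+\mu+C$. Caccioppoli's inequality, with a cut-off
at scale $R+\mu$, then gives
\begin{equation}\label{eq:cacc}
\int_{X_R}|a_0|^2\leq C(R+\mu)\qquad\text{for all }R\geq1 .
\end{equation}
The mean value inequality and Lemma \ref{lem:poincare} now yield
$\mu^2\leq C(1+\mu)/r$. Hence $\mu\leq C/r$.

The form $a_0$ solves a Dirac equation. Let $u$ be its product with a cut-off
function supported in $R/2\leq t\leq4R$ and equal to $1$ on $R\leq t\leq2R$. By
\eqref{eq:basic}, which is uniform on $\cN$, the square of the $L^2$ norm of
$u$ on any slice is at most
\[2\|u\|\,\|\partial_tu\|\leq CR^{-1}\int_{X_{4R}}|a_0|^2\leq C(1+1/(rR)).\]
Interior estimates on unit balls give the pointwise bounds. For bounded $t$,
use \eqref{eq:cacc} directly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}(4)]
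Let $\kappa(x)$ be the mean of $|a_0|^2$ over $Y$, and let $\omega_1$ be the
first K\"ahler form. By \eqref{eq:kernel}, $\kappa\,\omega_1$ is the mean of
$\scp{a_0\wedge a_1}+\scp{a_2\wedge a_3}$. Now $d_Aa_n=\nabla'_nF_A$.
Integrating by parts on $Y$, we find that $d(\kappa\,\omega_1)$ is the mean of
\[-\scp{F_A\wedge(\nabla'_0a_1-\nabla'_1a_0+\nabla'_2a_3-\nabla'_3a_2)},\]
which vanishes by \eqref{eq:coulomb}. The punctures contribute no boundary
term, since $F_A$ is bounded and $a_n=O(r^{-1/2})$. So $d\kappa\wedge\omega_1=0$,
and $\kappa$ is constant.

Let $q(x)$ be the mean of $|\Phi|^2$. Then $\Delta q=-2\kappa$, and
$q/t^2\to1$ by dominated convergence. The function $q-\kappa t^2$ has
polynomial growth and an exponentially decaying Laplacian, so it is $O(t)$.
Hence $\kappa=1$.
\end{proof}

We can now show that the two transforms take values where they should.

\begin{lemma}\label{lem:higgs}
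For every instanton $V$, the singularities of $\hat V$ are of Dirac type.
\end{lemma}

\begin{proof}
The Higgs field of $\hat V$ is $P\Phi$. For $\psi\in\hat V_z$, Proposition
\ref{prop:kernel}(3) and \eqref{eq:spread} give
\[\|\Phi\psi\|\leq\|t\psi\|+C\|\psi\|/r\leq C\|\psi\|/\dist(z,\Sigma_V).\]
The constant is uniform in $z$ by Lemma \ref{lem:decay} and Proposition
\ref{prop:kernel}(1).
\end{proof}

\begin{lemma}\label{lem:energy}
Let $M$ be a twisted monopole. For $t=t(x)$ large, the sections $u\in H$ of
$\Hom(M,E(x))$ satisfy
\begin{equation}\label{eq:gap}
\|u\|^2+\|b^*u\|^2\leq Ct^{-2/3}Q(u).
\end{equation}
In particular $Z_M$ is compact, and the curvature of $\check M$ is
$O(t^{-2/3})$, hence square integrable on the end.
\end{lemma}

\begin{proof}
The function $(t+C/r)^2-|\Phi|^2$ on $Y$ is nonnegative and has mean $O(t)$. So
$|\Phi|\geq t/2$ outside a set of measure $O(1/t)$. The Higgs field of $M$ has
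norm at most $t/4$ outside a set of measure $O(t^{-3})$. Off these two sets,
$|\nabla_0'u|\geq t|u|/4$. By the H\"older and Sobolev inequalities,
\[\|u\|^2\leq16t^{-2}Q(u)+Ct^{-2/3}\bigl(Q(u)+\|u\|^2\bigr).\]
This bounds $\|u\|^2$. Next, $|b|^2\leq C+C/(rt)$ and
$\|r^{-1/2}u\|\leq C\|u\|_{L^6}$, which bounds $\|b^*u\|^2$.

By the analogue of \eqref{eq:curv}, the curvature of $\check M$ at $x$ is at
most a constant times
\[\sup_z|F_{A_z}(x)|+\|b^*G'b\| .\]
The first term is $O(t^{-3/2})$, by Lemma \ref{lem:decay} and
$\epsilon$-regularity. The second is $O(t^{-2/3})$, by \eqref{eq:gap}.
\end{proof}

\section{Two norm identities and the inversion}\label{sec:inv}

Set
\[\nu=\frac{\vol Y}{2\pi^2}=\frac{2\pi}{\vol T}.\]
The first identity comes from the singularity of $G$ on the diagonal of $X$.

\begin{lemma}\label{lem:norm1}
Let $V$ have no null summand, and let $\varphi=2Gb^*\psi$ be as in Lemma
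\ref{lem:formal}. For all $x\in X$ and $v\in V_x$,
\[\int_Y|\varphi(x,z)v|^2\,dz=\nu|v|^2 .\]
\end{lemma}

\begin{proof}
Fix $x'\in X$. Let $\rho$ be the distance from $x'$ to $x$, and let $\tau$ be
radial parallel transport from $x'$ to $x$. Write the integral kernel of $G$
near the diagonal as
\[G(x,x')=\frac{\tau}{4\pi^2\rho^2}+G_{reg}(x,x').\]
Cut the first term off and apply $\Delta$ in radial gauge. Since $X$ is
Ricci-flat, the result is the delta function plus an error $O(1/\rho)$. This
error is compactly supported, and is smooth in $z$ with values in $L^3$. So
$G_{reg}(\cdot,x')$ and its $z$-derivatives are continuous. Put
$g(z)=\tr_EG_{reg}(x',x')$, an endomorphism of $V^*_{x'}$.

The function $g$ is bounded. Indeed, $\Hom(V,E)$ has no parallel section for
any $E\in\cN$. By compactness of $\cN$, for $R$ large,
$\|u\|_{L^2(X_R)}\leq C\|\nabla u\|$ uniformly in $z$. So $G$ is uniformly
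bounded from $L^2(X_R)$ to itself. The error above is also uniformly bounded in
$L^3$, and interior estimates bound $g$.

Let $\tau_E$ be the factor of $\tau$ acting on $E$. The $a_n$ are trace-free,
and $\sum_n|a_n(v')|^2=|a_0|^2$ for every unit tangent vector $v'$. Hence
\[\tr(\tau_E^{-1}\Delta'\tau_E)
=\textstyle\sum_n\tr\bigl((\nabla'_n\tau_E)^*\nabla'_n\tau_E\bigr)
=2\rho^2|a_0|^2+o(\rho^2).\]
Multiply the integral kernel of \eqref{eq:green} by $\tau^{-1}$, take the trace
over $E$, and let $x\to x'$. We obtain
\[\tr_{\C^2\otimes E}\,\varphi\varphi^*=\frac{|a_0|^2}{2\pi^2}+\Delta'g .\]
Integrate this against a function $\chi_\epsilon$ on $Y$ which cuts off the
$\epsilon$-balls about $\Sigma_V$. Since
$\|\Delta'\chi_\epsilon\|_{L^1}=O(\epsilon)$, the last term disappears in the
limit. The left side is nonnegative, so Proposition \ref{prop:kernel}(4) gives
the result.
\end{proof}

The second identity comes from a flux through the end of $X$.

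\begin{lemma}\label{lem:norm2}
Let $M$ be a twisted monopole. Let $\varphi$ be the inclusion of $\check M$,
and put $\psi=2G'b\varphi$. Let $f\geq0$ be a smooth function of integral $1$,
supported in a small ball of $Y$ where $M$ is smooth. Then $Z_M$ has measure
zero, and
\[\int_{X\setminus Z_M}\int_Yf\,|\psi|^2\ \leq\ \frac{\rk M}{\nu},\]
with equality if and only if $Z_M$ is empty.
\end{lemma}

\begin{proof}
Now let $\rho$ and $\tau$ be the distance and radial parallel transport on $Y$.
For $x\notin Z_M$, write
\[G'(z,z')=\frac{\tau}{4\pi\rho}+G'_{reg}(z,z').\]
As before, the parametrix has an error $O(1/\rho)$, which lies in $L^2$. So
$G'_{reg}$ is continuous, together with its $x$-derivatives. Put
\[g(x)=\int_Yf(z)\operatorname{Tr}G'_{reg}(z,z)\,dz,\]
where $\operatorname{Tr}$ is the full trace. This time
$\operatorname{Tr}(\tau^{-1}\Delta\tau)/\rho\to0$ on the diagonal. So
\eqref{eq:green2} gives
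\begin{equation}\label{eq:super}
\Delta g=\int_Yf|\psi|^2\geq0\qquad\text{on }X\setminus Z_M .
\end{equation}

We first study $g$ on the end. Near the support of $f$, Proposition
\ref{prop:kernel}(2) shows that the connection is bounded with all derivatives,
and that $-\nabla_0'^{\,2}=t^2+O(t)$. As a parametrix with pole at $z'$, take a
cut-off of $e^{-t\rho}\tau/(4\pi\rho)$. Its error $\mathsf e$ is
$O(te^{-t\rho}/\rho)$, so $\|\mathsf e\|_{L^2}=O(t^{1/2})$. By Kato's
inequality, $u=G'\mathsf e$ satisfies
\[(d^*d+t^2/4)|u|\leq|\mathsf e|\]
on a fixed ball about $z'$. Pair this inequality with a cut-off of
$e^{-t\rho/2}/(4\pi\rho)$, whose $L^2$ norm is $O(t^{-1/2})$. Using
\eqref{eq:gap} to bound $\|u\|$, we get
\[|u(z')|\leq Ct^{-1/2}\|\mathsf e\|+Ce^{-ct}\|u\|=O(1).\]
The regular part of $e^{-t\rho}/(4\pi\rho)$ at $\rho=0$ is $-t/4\pi$, and
$\Hom(M,E(x))$ has rank $2\rk M$. Therefore
\begin{equation}\label{eq:slope}
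g=-\frac{\rk M}{2\pi}\,t+O(1).
\end{equation}

Next let $x_0\in Z_M$. Define $g_1$ like $g$, using $(\Delta'+1)^{-1}$ in place
of $G'$. It is locally bounded on all of $X$. In terms of the eigenvalues
$\lambda_1\leq\lambda_2\leq\cdots$ and orthonormal eigensections $u_i$ of
$\Delta'$,
\[g=g_1+\sum_i\frac{\int f|u_i|^2}{\lambda_i(\lambda_i+1)}.\]
Using a parallel section at $x_0$ as a test function gives
$\lambda_1(x)\leq C\dist(x,x_0)^2$. As $x\to x_0$, the section $u_1$ approaches
the space of parallel sections, and these have constant pointwise norm. So
$\int f|u_1|^2$ stays bounded below. Hence, near $x_0$,
\begin{equation}\label{eq:pole}
g(x)\geq c\,\dist(x,x_0)^{-2}-C,\qquad c>0 .
\end{equation}

Set $g=+\infty$ on $Z_M$. By \eqref{eq:super} and \eqref{eq:pole}, each
function $\min(g,N)$ is superharmonic on $X$. So $g$ is superharmonic, and it
is finite on the end. It is therefore locally integrable, and $Z_M$ has measure
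zero. The distribution $\Delta g$ is a positive measure. By \eqref{eq:slope},
its total mass is $\rk M\cdot\vol T/2\pi=\rk M/\nu$. By \eqref{eq:pole}, it has
an atom at every point of $Z_M$. Together with \eqref{eq:super}, this proves
the lemma.
\end{proof}

\begin{proposition}\label{prop:inv1}
If $V$ has no null summand, then neither does $M=\hat V$, and
$\nu^{-1/2}\varphi$ is an isomorphism of instantons $V\to\check M$.
\end{proposition}

\begin{proof}
By \eqref{eq:system} and Lemma \ref{lem:norm1}, $\eta=\nu^{-1/2}\varphi$ maps
$V_x$ isometrically into $\ker\DD'^*\cap L^2$, for every $x$.

The section $\psi$ is built from unit harmonic spinors. So $\psi$ and its
$x$-derivatives are bounded, uniformly in $z$ and locally uniformly in $x$.
Apply interior estimates on $X$ to $\Delta\varphi=2b^*\psi$, and integrate over
$Y$. By Lemma \ref{lem:norm1} and the bound $O(r^{-1/2})$ on $b$ and its
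derivatives, all $x$-derivatives of $\varphi$ lie in $L^2(Y)$, locally
uniformly in $x$. Then $\nabla'_n\psi=-\frac12\DD e_n\varphi$ lies in $L^2(Y)$
as well. Hence $\psi(x,\cdot)\in H$.

This has two consequences on $X\setminus Z_M$. First,
$\nabla_k\varphi=-\frac12\DD'e_k\psi$ is orthogonal to $\ker\DD'^*$, so $\eta$
is parallel. Second, $\Delta'\psi=2b\varphi$ gives $\psi=2G'b\varphi$.

Let $\tilde\psi$ be the section that Lemma \ref{lem:norm2} attaches to $M$.
Decompose $\check M=\eta(V)\oplus V'$ orthogonally. By the second consequence,
the component of $\tilde\psi$ along $\eta(V)$ is $\nu^{-1/2}\psi$. Write
$\psi'$ for its component along $V'$. Since $\int_X|\psi|^2=\rk M$ for each
$z$, and $Z_M$ has measure zero,
\[\frac{\rk M}{\nu}\ \geq\ \int_{X\setminus Z_M}\int_Yf|\tilde\psi|^2
=\frac{\rk M}{\nu}+\int_{X\setminus Z_M}\int_Yf|\psi'|^2 .\]
So equality holds. Thus $Z_M$ is empty, and $\psi'=0$ where $f>0$.

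Applying $\Delta'$, we see that every $\varphi'\in V'_x$ satisfies
$b\varphi'=0$ where $f>0$. For $x$ far out, $b$ is close to $\sigma$ there,
hence invertible. So $\varphi'$ vanishes on an open set, and everywhere by
unique continuation. Therefore $V'=0$.
\end{proof}

\begin{proposition}\label{prop:inv2}
If $M$ has no null summand, then neither does the instanton $V=\check M$, and
$\hat V\cong M$.
\end{proposition}

\begin{proof}
We may assume that $M$ is irreducible. By Lemma \ref{lem:energy}, $V$ is an
instanton. Let $\varphi$ and $\psi$ be as in Lemma \ref{lem:norm2}. That lemma
shows that $\psi\neq0$.

The $L^2(Y)$ norms of $\varphi$ and $\psi$ are bounded on $X$, by
\eqref{eq:gap}. Locally in $z$, the coefficients of $\DD'$ and their
$z$-derivatives are $O(t)$. Interior estimates on $Y$ then bound $\varphi$,
$\psi$ and their $z$-derivatives by powers of $t$. For $z\notin\Sigma_V$ in the
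domain of $M$, the equation $\DD^*\psi=0$ and Lemma \ref{lem:fred}(2) show that
$\psi$ defines a map $M_z\to\hat V_z$. Pair the equation
$\nabla'_n\psi=-\frac12\DD e_n\varphi$ with an element of $\hat V_z$, which
decays exponentially, and integrate by parts. The result is zero, so this map
is parallel. It is nonzero, hence injective, and
\[\hat V\cong M\oplus M'\]
for some twisted monopole $M'$.

Write $V=V_0\oplus V_1$, where $V_0$ is the sum of the null summands. These
transform to zero by \eqref{eq:rank}, so $\hat V=\hat V_1$. By Proposition
\ref{prop:inv1}, $M'$ has no null summand, and
\[V_1\cong\check M\oplus\check M'=V\oplus\check M' .\]
Comparing ranks gives $V_0=0$ and $\check M'=0$. The case of equality in Lemma
\ref{lem:norm2}, applied to $M'$, now gives $\rk M'=0$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\end{document}
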